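\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\xx}{\mathbf{x}}

\begin{document}

\title{Small gaps in the spectrum of tori: Poisson laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gaps below the Planck scale, counted without forced repetitions, have Poisson statistics for almost every flat torus of any dimension $d\geq 2$ and for almost every rectangular two-torus. We also find the limit law of the smallest gap, measured in Planck units. In both families the intensity differs from that of the Berry--Tabor model.
\end{abstract}

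\maketitle

\section{Introduction}

At which energies does a typical flat torus come closest to having an accidental multiple eigenvalue? Let $\mathcal P_d$ be the cone of positive definite real quadratic forms in $d\geq 2$ variables, and let $\omega_d$ be the volume of the unit ball. For $Q\in\mathcal P_d$ the numbers
\[
\Lambda(m)=\frac{\omega_d}{2\sqrt{\det Q}}\,Q[m]^{d/2},\qquad m\in(\Z^d\setminus\{0\})/\pm,
\]
form the desymmetrized spectrum of a flat torus, rescaled to have mean spacing one. We order them as $\Lambda_1\leq\Lambda_2\leq\dots$. The geodesic flow is integrable, and Berry and Tabor \cite{BT} predicted that for generic $Q$ this sequence resembles a Poisson process.

The evidence comes from correlations of low order. For $d=2$ the pair correlation was found by Sarnak \cite{Sa} for almost all tori, and by Eskin, Margulis and Mozes \cite{EMM} for diophantine tori; see \cite{LMW} for a power saving. The triple correlation was computed on average in \cite{ABR}. For $d\geq 3$ see \cite{Va, KMW}.

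A Poisson process has about $N\Delta$ gaps of size at most $\Delta$ below the energy $N$, so its gaps run out at the Planck scale $\Delta=1/N$. The study of this scale for rectangles began in \cite{BBRR} and was continued in \cite{AEM}. Blomer and Radziwi\l\l\ \cite{BR} proved that the count $N\Delta$ is asymptotically correct for $\Delta$ as small as $N^{-1+\varepsilon}$, both for almost all two-tori and for almost all rectangular ones. In this paper we pass below the Planck scale and determine the distribution of the gaps that occur there.

By a \emph{gap} we mean a pair of eigenvalues with different labels. Its \emph{energy} $E$ is the smaller of the two, and its \emph{size} $\delta$ is their distance, so that $E\delta$ is the size in Planck units. A very small gap closes on a nearby hypersurface in the parameter space. We put two gaps into the same \emph{class} if they close on the same hypersurface. For instance, doubling both labels preserves the class. Such repetitions are forced, and we count each class once.

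Let $\mathcal N(N,\eta)$ be the number of classes containing a gap with $E\leq N$ and $E\delta\leq\eta$. Given $\beta>0$, take from each class the gap of lowest energy, if there is one, that satisfies
\begin{equation}\label{small}
E\geq 3,\qquad \delta\leq\frac{1}{E(\log E)^{\beta}},
\end{equation}
and let $E_1\leq E_2\leq\dots$ be the energies of these gaps. A non-decreasing sequence $(x_j)$ has \emph{Poissonian spacings} if for all $k\geq1$ and $s_1,\dots,s_k\geq 0$
\[
\lim_{n\to\infty}\frac1n\#\{j\leq n\mid x_{j+i}-x_{j+i-1}>s_i\text{ for }1\leq i\leq k\}=e^{-s_1-\dots-s_k}.
\]

\begin{theorem}\label{thm1}
Let $d\geq 2$ and $\vartheta_d=(1+2^{1-d})\zeta(d)^{-2}$.

{\rm (a)} Let $Q\in\mathcal P_d$ be random with an absolutely continuous law, and let $y>0$. As $N\to\infty$, the law of $\mathcal N(N,y/\log N)$ tends to the Poisson law of mean $\vartheta_dy$. In particular
\[
\mathbb P\Big(\min_{\Lambda_j\leq N}\Lambda_j(\Lambda_{j+1}-\Lambda_j)>\frac{y}{\log N}\Big)\longrightarrow e^{-\vartheta_dy}.
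\]

{\rm (b)} Let $0<\beta\leq 1$. For almost all $Q\in\mathcal P_d$ the sequence $x_j=\vartheta_d\int_1^{\log E_j}u^{-\beta}du$ is infinite and has Poissonian spacings.
\end{theorem}

For a Poisson process the limit in (a) would be $e^{-y}$, whereas $\vartheta_2=54/\pi^4=0.554\ldots$. Part (b) concerns the spectrum of a single torus and involves no averaging over $Q$.

Rectangular two-tori form a null set in $\mathcal P_2$, and they behave differently. Their desymmetrized spectrum is
\[
\frac{\pi}{4}\big(\alpha^{1/2}m^2+\alpha^{-1/2}n^2\big),\qquad (m,n)\in\Z_{\geq0}^2\setminus\{0\},
\]
with a parameter $\alpha>0$. We use the same terminology; a class now consists of the gaps that close at a given rational value of $\alpha$. Put
\[
c=1-\frac{1+\log\log 2}{\log 2}=0.086\ldots.
\]

\begin{theorem}\label{thm2}
There is a non-decreasing function $K(u)\asymp u^{1-2c}(\log u)^{-3}$, independent of $\alpha$ and given explicitly by \eqref{defK}, with the following properties.

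{\rm (a)} Let $\alpha>0$ be random with an absolutely continuous law, and let $y>0$. As $N\to\infty$, the law of $\mathcal N(N,y/K(\log N))$ tends to the Poisson law of mean $y$. In particular
\[
\mathbb P\Big(\min_{\Lambda_j\leq N}\Lambda_j(\Lambda_{j+1}-\Lambda_j)>\frac{y}{K(\log N)}\Big)\longrightarrow e^{-y}.
\]

{\rm (b)} Let $0<\beta<1-2c$. For almost all $\alpha>0$ the sequence $x_j=\int_1^{\log E_j}u^{-\beta}dK(u)$ is infinite and has Poissonian spacings.
\end{theorem}

The upper limits for $\beta$ are sharp in both theorems. For larger $\beta$ our first moment estimates and the Borel--Cantelli lemma show that almost surely there are only finitely many $E_j$.

Both proofs couple the spectrum with a Poisson process. The gaps at energy about $N$ are essentially determined by the parameter to precision $N^{-2}$, and the main task is to show that a slightly lower precision gives no information about their expected number. For Theorem \ref{thm1} this follows from the transversality of the hyperplanes on which gaps close, by an energy estimate in the spirit of Kaufman \cite{Ka}.

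For Theorem \ref{thm2} we must show that the \emph{distinct} quotients of entries of a multiplication table are equidistributed in very short intervals. The relevance of the multiplication table was noticed in \cite{BBRR}, and its size is given by Ford's theorem \cite{Fo}. As in \cite{BR}, high frequencies are treated by the method of Matom\"aki and Radziwi\l\l\ \cite{MR}. Low frequencies need a different argument, since Ford's theorem gives only an order of magnitude. We avoid evaluating a main term by dilating the logarithms of all large prime factors of the numerator simultaneously. This moves a fraction but preserves its balanced factorizations.

Poisson laws on a logarithmic scale go back to Doeblin's work on continued fractions \cite{Do}, and have been obtained for random lattices from multiple mixing, see e.g.\ \cite{BG}. Like these results, ours draw their independence from the presence of many scales. We do not obtain the Berry--Tabor gap distribution at the mean spacing, nor the law of the unweighted minimum of $\Lambda_{j+1}-\Lambda_j$. Both would require independence within a single dyadic range of energies.

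\section{Proof of Theorem \ref{thm1}}

We begin with a criterion that serves for both theorems. Let $\mathcal D$ be a cube in a Euclidean space, with normalized Lebesgue measure and expectation $\EE$. Let $\EE_u$ be the conditional expectation with respect to the partition of $\mathcal D$ into dyadic subcubes of relative side length $2^{-\lceil 2u/\log 2\rceil}\asymp e^{-2u}$. Suppose that we are given a countable family of measurable maps $(t_i,z_i):\mathcal D\to\R\times[0,\infty)$, and put
\[
X(u,v,\eta)=\#\{i\mid u<t_i\leq v,\ z_i\leq\eta\}.
\]
Let $\kappa(u)$ be either $1$ or $u^{-2c}(\log u)^{-3}$, and let $K\geq 0$ be non-decreasing and right-continuous on $[1,\infty)$. We call the family \emph{admissible with mean $K$} if
\begin{equation}\label{H0}
\EE X(-\infty,u,\eta)\ll\eta u\qquad(u\geq1,\ 0<\eta\leq1),
\end{equation}
and if the following holds for every fixed $0<\gamma\leq 1/5$. Whenever $u$ is large and
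\begin{equation}\label{range}
\tfrac12u^{\gamma}\leq v-u\leq u,\qquad u^{-3}\leq\eta\leq1,
\end{equation}
the function $X=X(u,v,\eta)$ is a sum of $O(e^{2v})$ indicator functions of sets that meet every line in $O(1)$ intervals, and with $\lambda=\eta(K(v)-K(u))$ we have
\begin{align}
K(v)-K(u)&\asymp(v-u)\kappa(u),\label{H1}\\
\EE\,|\EE_{u-u^{\gamma}}X-\lambda|&\ll\lambda u^{-\gamma/10},\label{H2}\\
\EE\, X(X-1)&\ll\eta(v-u)\lambda.\label{H3}
\end{align}
Implied constants may depend on $\mathcal D$ and $\gamma$ throughout the paper.

\begin{prop}\label{prop3}
Consider an admissible family with mean $K$.

{\rm (a)} For $y>0$ the law of $X(-\infty,U,y/K(U))$ tends to the Poisson law of mean $y$ as $U\to\infty$.

{\rm (b)} Let $\beta>0$ be such that $\Psi(t)=\int_1^tu^{-\beta}dK(u)$ is unbounded. Then the following holds almost surely. Let $\mathcal T$ be any set of indices with $t_i\geq1$ which, up to finitely many exceptions, contains every $i$ with $z_it_i^{\beta}\leq1-t_i^{-1/2}$ and no $i$ with $z_it_i^{\beta}>1+t_i^{-1/2}$. Then $\mathcal T$ is infinite, and the numbers $\Psi(t_i)$, $i\in\mathcal T$, arranged in increasing order, have Poissonian spacings.
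\end{prop}

The proof is given in Section \ref{sec3}. To prove Theorem \ref{thm1}, we may assume that $Q$ is uniformly distributed in a closed cube $\mathcal D\subseteq\mathcal P_d$, since countably many such cubes cover $\mathcal P_d$ and step functions are dense in $L^1$.

A gap is represented by eight vectors $\mm=(m,m')\in\Z^{2d}$, which differ by signs and order. We always write
\[
a=m-m',\qquad b=m+m'.
\]
Thus $a,b\neq0$ and $a\equiv b\pmod 2$, and in terms of the bilinear form of $Q$ we have
\begin{equation}\label{ab}
Q[m]-Q[m']=Q(a,b),\qquad Q[m]+Q[m']=\tfrac12(Q[a]+Q[b]).
\end{equation}
Since $E\gg1$, we have $Q(a,b)\ll E\delta$. Hence $a$ and $b$ are linearly independent once $E\delta$ is small enough. The gap then closes on the hyperplane $Q(a,b)=0$, and its class corresponds to the unordered pair of lines $\{\R a,\R b\}$.

Let $\mathcal S$ be the set of $\mm$ such that $a,b$ are linearly independent and either
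\begin{itemize}
\item $a$ and $b$ are primitive and congruent modulo $2$, or
\item $a/2$ and $b/2$ are primitive integer vectors and incongruent modulo $2$.
\end{itemize}
We call the corresponding gaps \emph{primitive}. Each class contains exactly one primitive gap, and the others arise from it by multiplying $a$ and $b$ by non-zero integers.

Consider an imprimitive gap with $E\delta$ small enough. By \eqref{ab}, both of its values $Q[m]$, $Q[m']$ exceed both values of the associated primitive gap, and their distance is at least as large. As $x^{d/2}$ is convex, the primitive gap has smaller energy and no larger size. Therefore $\mathcal N(N,\eta)$ counts the primitive gaps with $E\leq N$ and $E\delta\leq\eta$ when $\eta$ is small. Likewise, apart from finitely many terms, the $E_j$ are the energies of the primitive gaps satisfying \eqref{small}. Theorem \ref{thm1} is now a consequence of Proposition \ref{prop3} and the following result, which we prove in Section \ref{sec4}.

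\begin{prop}\label{prop4}
The family $(\log E,E\delta)$, indexed by the primitive gaps, is admissible with $\kappa=1$ and mean $K(u)=\vartheta_du$.
\end{prop}

\section{Proof of Proposition \ref{prop3}}\label{sec3}

\subsection{A coupling}
Let $u_0<u_1<\dots$ be a finite or infinite sequence with $u_0$ large and $u_{j+1}-u_j\asymp u_j^{2\gamma}$. Let $u_j^{-3}\leq\eta_j\leq u_j^{-3\gamma}$ and $X_j=X(u_j,u_{j+1},\eta_j)$, and let $\lambda_j$ be any numbers with
\[
\lambda_j=(1+O(u_j^{-\gamma}))\,\eta_j\,(K(u_{j+1})-K(u_j)).
\]
By \eqref{H1} we have $u_j^{-4}\ll\lambda_j\ll u_j^{-\gamma}$. We claim that, on an enlarged probability space, there are independent Poisson variables $P_j$ of mean $\lambda_j$ with
\begin{equation}\label{couple}
\EE|X_j-P_j|\ll\lambda_ju_j^{-\gamma/10}.
\end{equation}

Put $X_j'=X(u_j+2u_j^{\gamma},\,u_{j+1}-u_j^{\gamma},\,\eta_j)$. Applying \eqref{H1} and \eqref{H2} to the three pieces of $(u_j,u_{j+1}]$, we get
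\[
\EE(X_j-X_j')+\EE|\EE_{u_j}X_j'-\lambda_j|\ll\lambda_ju_j^{-\gamma/10}.
\]
If $f$ is the indicator function of a set meeting every line in $O(1)$ intervals, then $\EE|f-\EE_uf|\ll e^{-2u}$, as one sees by averaging one coordinate at a time. Hence $\EE|X_j'-\EE_{u_{j+1}}X_j'|\ll\exp(-2u_j^{\gamma})$. Let $Z_j$ be the indicator function of the event $\EE_{u_{j+1}}X_j'>1/2$. Then
\[
|X_j'-Z_j|\leq2|X_j'-\EE_{u_{j+1}}X_j'|+X_j'(X_j'-1).
\]
Writing $\pi_j=\EE_{u_j}Z_j$ and using \eqref{H3}, we conclude that
\begin{equation}\label{Z}
\EE|X_j-Z_j|+\EE|\pi_j-\lambda_j|\ll\lambda_ju_j^{-\gamma/10}.
\end{equation}

The rest is a standard construction, cf.\ \cite{Se}. Take new independent variables $V_j$, uniform on $[0,1]$. Put $W_j=\pi_jV_j$ if $Z_j=1$, and $W_j=\pi_j+(1-\pi_j)V_j$ if $Z_j=0$. Given the dyadic cube of level $u_j$ and $V_0,\dots,V_{j-1}$, the variable $W_j$ is uniform on $[0,1]$, while $W_0,\dots,W_{j-1}$ are determined. So the $W_j$ are independent and uniform, and almost surely $Z_j=1$ exactly when $W_j\leq\pi_j$. Let $P_j$ be the non-increasing function of $W_j$ that has the Poisson law of mean $\lambda_j$. Then $\EE|Z_j-P_j|\leq\EE|\pi_j-\lambda_j|+O(\lambda_j^2)$, and \eqref{couple} follows from \eqref{Z}.

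\subsection{Proof of (a)}
By \eqref{H1} we have $K(U)\asymp U\kappa(U)$, so $\eta=y/K(U)$ satisfies $U^{-1}\ll\eta\ll U^{-4/5}$. We take $\gamma=1/5$ and $\eta_j=\eta$, and let the $u_j$ subdivide $(U^{1/2},U]$. By \eqref{H0} and \eqref{couple},
\[
\EE\Big|X(-\infty,U,\eta)-\sum_jP_j\Big|\ll\eta U^{1/2}+U^{-1/100}.
\]
The sum of the $P_j$ is a Poisson variable of mean $y+o(1)$.

\subsection{Proof of (b)}
Necessarily $\beta\leq1$. We take $\gamma=\beta/5$ and $u_{j+1}=u_j+u_j^{2\gamma}$, and put
\[
X_j^{\pm}=X\big(u_j,u_{j+1},(1\pm u_j^{-1/3})u_j^{-\beta}\big),\qquad\lambda_j=\Psi(u_{j+1})-\Psi(u_j).
\]
Let $P_j$ be coupled with $X_j^-$ as in \eqref{couple}. Placing $P_j$ independent uniform points in $(\Psi(u_j),\Psi(u_{j+1})]$ for each $j$, we obtain a Poisson process of intensity one on a half-line. By the law of large numbers it has Poissonian spacings almost surely.

For large $j$, the number of $i\in\mathcal T$ with $u_j<t_i\leq u_{j+1}$ lies between $X_j^-$ and $X_j^+$. It therefore differs from $P_j$ by at most $D_j=|X_j^--P_j|+X_j^+-X_j^-$. By \eqref{H2} and \eqref{couple} we have $\EE D_j\ll\lambda_ju_j^{-\gamma/10}$. Since $\Psi(u)\ll u$, it follows that
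\[
\sum_j\frac{\EE D_j}{\Psi(u_{j+1})}\ll\sum_j\frac{\Psi(u_{j+1})-\Psi(u_j)}{\Psi(u_{j+1})^{1+\gamma/10}}<\infty.
\]
Kronecker's lemma gives $\sum_{j<n}D_j=o(\Psi(u_n))$ almost surely. As $\lambda_j\to0$, the sequence $\Psi(t_i)$ arises from the Poisson process by deleting and inserting sets of density zero and moving the other points by $o(1)$. These operations preserve Poissonian spacings.

\section{Proof of Proposition \ref{prop4}}\label{sec4}

The definitions of $a,b,E,\delta$ make sense for real $\mm$. Let $\ell_{\mm}$ be the linear form $Q\mapsto Q(a,b)$ on the Euclidean space of symmetric matrices, so that $|\ell_{\mm}|\asymp|a||b|$. Let $Q$ lie in a fixed compact subset of $\mathcal P_d$. If $E\asymp R^d\gg1$ and $E\delta\ll\eta\leq1$, then
\begin{equation}\label{slab}
|m|\asymp|m'|\asymp R,\qquad \ell_{\mm/R}(Q)\ll\sigma:=\eta R^{-2d}.
\end{equation}
The expected number of such gaps is thus $\ll\sigma\sum_{0<|a|,|b|\ll R}R^2/(|a||b|)\ll\eta$, which gives \eqref{H0}. Moreover, only $O(e^{2v})$ gaps can contribute to $X(u,v,\eta)$, and each does so on a semi-algebraic set of bounded complexity. Since \eqref{H1} is trivial, it remains to prove \eqref{H2} and \eqref{H3}.

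\subsection{Transversality and proof of \eqref{H3}}
Let $\angle$ denote the angle between lines. If $R$ is large and $|a|,|b|\geq1$, then \eqref{slab} forces $\angle(a,b)\gg1$. We call $\mm$ \emph{relevant at scale $R$} if $1\leq|a|,|b|\ll R$ and $\angle(a,b)\gg1$. For $\mm,\tilde\mm$ relevant at scales $R,\tilde R$, put
\[
J=|\ell_{\mm/R}\wedge\ell_{\tilde\mm/\tilde R}|\ll1.
\]
With $s=11/10$ we claim that
\begin{equation}\label{energy}
\sum J^{-s}\ll(R\tilde R)^{2d},
\end{equation}
where the sum runs over relevant $\mm,\tilde\mm\in\mathcal S$ representing different gaps. We also claim the same bound when one or both sums are replaced by integrals over all relevant real vectors.

By unique factorization of polynomials, the map $(\R a,\R b)\mapsto\R\ell_{\mm}$ is a two-to-one immersion on pairs of distinct lines. By compactness, after possibly exchanging $\tilde a$ and $\tilde b$, we have
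\[
J\gg\frac{|a||\tilde a|}{R\tilde R}\cdot\frac{|b||\tilde b|}{R\tilde R}\,\big(\angle(a,\tilde a)+\angle(b,\tilde b)\big).
\]

Next, the number of pairs of integer vectors with $|a|\asymp A$, $|\tilde a|\asymp\tilde A$ and $0<\angle(a,\tilde a)\leq\varphi$ is $O(\varphi(A\tilde A)^d)$. To see this, assume $A\leq\tilde A$ and fix $a$. The vector $a$ and all possible $\tilde a$ lie in a symmetric cylinder of length $O(\tilde A)$ and radius $O(\varphi\tilde A)$. If there is any $\tilde a$, the integer points of the cylinder span a space of dimension $k\geq2$. By Blichfeldt's inequality their number is bounded by a constant times the $k$-dimensional volume of the section by this space, which is $\ll\tilde A(\varphi\tilde A)^{k-1}\ll\varphi\tilde A^d$. The corresponding bound for volumes is trivial.

A dyadic decomposition, using $s<d$ and $s/2<1$, now gives
\[
\sum_{\angle(a,\tilde a)\neq0}\Big(\frac{R\tilde R}{|a||\tilde a|}\Big)^s\angle(a,\tilde a)^{-s/2}\ll(R\tilde R)^d.
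\]
By the inequality of arithmetic and geometric means, this handles all terms of \eqref{energy} in which both angles are non-zero. It handles the versions with integrals in the same way. If, say, $\angle(a,\tilde a)=0$, then $\tilde a\in\{\pm a,\pm2a,\pm a/2\}$ and $\angle(b,\tilde b)\gg(R\tilde R)^{-1}$. These terms contribute
\[
\ll(R\tilde R)^sR^{\max(d-2s,0)}\cdot(R\tilde R)^{d+s-1}\ll(R\tilde R)^{2d},
\]
and \eqref{energy} is proved.

Two slabs as in \eqref{slab}, with parameters $\sigma$ and $\tilde\sigma$, meet inside $\mathcal D$ in a set of measure $O(\sigma\tilde\sigma/J)$. We sum this using \eqref{energy}, and then sum over $O((v-u)^2)$ pairs of dyadic scales. This gives $\EE X(X-1)\ll\eta^2(v-u)^2$, which is \eqref{H3}.

\subsection{Proof of \eqref{H2}}
Primitive vectors have density $1/\zeta(d)$ and are equidistributed in the non-zero classes modulo $2$. The lattice $a\equiv b\pmod2$ has index $2^d$. So $\mathcal S$ has density
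\[
\frac{2^d}{\zeta(d)^2}\Big(\frac1{2^d-1}+\frac{1}{4^d}\cdot\frac{2^d-2}{2^d-1}\Big)=\vartheta_d
\]
in $\Z^{2d}$. More precisely, if $f$ is supported in a fixed ball and has Lipschitz constant $L$, then M\"obius inversion gives
\begin{equation}\label{equi}
\sum_{\mm\in\mathcal S}f(\mm/R)=\vartheta_dR^{2d}\int f+O(LR^{2d-1}\log R).
\end{equation}

We split $(u,v]$ into intervals $(w,w']$ with $1\leq w'-w\leq2$. It suffices to show
\begin{equation}\label{goal}
\EE\big|\EE_{u-u^\gamma}X(w,w',\eta)-\vartheta_d\eta(w'-w)\big|\ll\eta/u.
\end{equation}
Put $R=e^{w/d}$. Let $V$ and $W$ be both majorants or both minorants of the indicator functions of $(0,w'-w]$ and $[0,1]$. We take them with values in $[0,1]$, with Lipschitz constant $O(u)$, and equal to the indicator functions except within $1/u$ of the endpoints. Define
\[
g_{\mm}(Q)=V(\log E-w)\,W(E\delta/\eta),\qquad \tilde X=\frac18\sum_{\mm\in\mathcal S}g_{\mm}.
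\]
It is enough to prove \eqref{goal} for $\tilde X$.

The map $m\mapsto\Lambda(m)$ sends Lebesgue measure to twice Lebesgue measure. So for every $Q$ we have
\[
\frac18\int_{\R^{2d}}g_{\mm}(Q)\,d\mm=\eta\int_{\R}V\int_0^\infty W=\eta(w'-w)+O(\eta/u).
\]
By \eqref{slab}, the region $\min(|a|,|b|)<1$ contributes $O(\eta R^{1-d})$ to this integral. Let $\nu$ be the counting measure on $\mathcal S$, let $\nu_0$ be $\vartheta_d$ times Lebesgue measure on $\{|a|,|b|\geq1\}$, and put $Y=\int g_{\mm}\,d(\nu-\nu_0)(\mm)$. Let $\phi$ be the uniform probability density on the cube of side $r=u^{-1}e^{-2(u-u^\gamma)}$ centred at $0$. Fix a smooth $F\geq0$ with compact support in $\mathcal P_d$ and $F=1$ near $\mathcal D$. We will show that
\begin{equation}\label{var}
\int F\,|Y*\phi|^2\ll\eta^2u^{-2}.
\end{equation}

This implies \eqref{goal}. Indeed, it gives $\tilde X*\phi=\vartheta_d\eta(w'-w)+O(\eta/u)$ in $L^1$ of a neighbourhood of $\mathcal D$. If $\mathcal B$ is a dyadic cube of level $u-u^\gamma$, then $\int_{\mathcal B}\tilde X$ lies between the integrals of $\tilde X*\phi$ over the two concentric cubes whose sides are shorter and longer by $r$. These cubes have volume $(1+O(1/u))\,\mathrm{vol}(\mathcal B)$, and they have bounded overlap as $\mathcal B$ varies.

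The left side of \eqref{var} is an average, over $h,\tilde h$ in the support of $\phi$, of
\[
\iint\mathcal K\,d(\nu-\nu_0)(\mm)\,d(\nu-\nu_0)(\tilde\mm),\qquad\mathcal K=\int F(Q)\,g_{\mm}(Q+h)\,g_{\tilde\mm}(Q+\tilde h)\,dQ.
\]
First consider the terms in which $\mm,\tilde\mm\in\mathcal S$ represent the same gap. By \eqref{slab} we have $g_{\mm}*\phi\ll\sigma/(r|\ell_{\mm/R}|)$ and $\int F\cdot(g_{\mm}*\phi)\ll\sigma/|\ell_{\mm/R}|$. After averaging over $h,\tilde h$, these terms therefore contribute
\[
\ll\frac{\sigma^2}{r}\sum_{0<|a|,|b|\ll R}\frac{R^4}{|a|^2|b|^2}\ll\frac{\sigma^2R^{2d}u^2}{r}\ll\eta^2u^3e^{-2u^\gamma}.
\]

For the other terms we fix $h,\tilde h$ and use $\mathcal K\ll\sigma^2/J$. We split the double integral by a smooth partition of unity at $J\asymp J_0$, where $J_0$ is a small negative power of $R$. By \eqref{energy}, the part $J\ll J_0$ is $O(\eta^2J_0^{1/10})$.

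In the part $J\gg J_0$ the restriction $|a|,|b|\geq1$ is void. Put $\xx=\mm/R$ and $\tilde\xx=\tilde\mm/R$. By homogeneity $E\delta=R^{2d}|\ell_{\xx}(Q)|\,\Theta(Q,\xx)$, where $\Theta$ is positive and locally Lipschitz for $m,m'\neq0$. Hence
\[
g_{\mm}(Q)=G\big(Q,\xx,\ell_{\xx}(Q)/\sigma\big)
\]
near the support of $F$, where $G$ is bounded, has bounded support and has Lipschitz constant $O(u)$. Let $\Pi$ be the common kernel of $\ell_{\xx}$ and $\ell_{\tilde\xx}$, and let $e,\tilde e$ be the basis of $\Pi^\perp$ dual to these two forms. Substituting
\[
Q=Q_0+(\sigma t-\ell_{\xx}(h))\,e+(\sigma\tilde t-\ell_{\tilde\xx}(\tilde h))\,\tilde e,\qquad Q_0\in\Pi,
\]
we obtain
\[
\mathcal K=\frac{\sigma^2}{J}\int_{\Pi}\int_{\R^2}F(Q)\,G(Q+h,\xx,t)\,G(Q+\tilde h,\tilde\xx,\tilde t)\,dt\,d\tilde t\,dQ_0.
\]
Here $Q_0,t,\tilde t$ are bounded. The vectors $e,\tilde e$, and locally an orthonormal basis of $\Pi$, depend smoothly on $\xx$ with derivatives $\ll J^{-O(1)}$. So $\mathcal K$, multiplied by the cut-off, has Lipschitz constant $\ll\sigma^2uJ_0^{-O(1)}$ in $\xx$. We apply \eqref{equi} in $\mm$ and estimate trivially in $\tilde\mm$. This bounds the part $J\gg J_0$ by $O(\eta^2u^2J_0^{-O(1)}R^{-1})$. Choosing the exponent of $J_0$ small enough, we obtain \eqref{var}.

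\section{Proof of Theorem \ref{thm2}}

We may assume that $x=\log\alpha$ is uniformly distributed in a compact interval $\mathcal D\subseteq[-C,C]$, where $C\geq1$. From now on $\kappa(u)=u^{-2c}(\log u)^{-3}$. For positive integers $n,p,q$ put
\[
\chi(n)=\min_{\substack{st=n\\ s\equiv t\ (2)}}\frac12\Big(\frac st+\frac ts\Big),\qquad h(p,q)=\min_{l\geq1}\,l^2\big(\chi(lp)+\chi(lq)\big),
\]
where $s,t,l$ are positive integers and an empty minimum is $\infty$. Then $2\leq h(p,q)<\infty$. For a fraction $r=p/q$ in lowest terms put $H(r)=\frac{\pi^2}{32}\,pq\,h(p,q)$, and define
\begin{equation}\label{defK}
K(u)=\sum_{q\leq e^u}\ \sum_{\substack{q<p\leq eq\\(p,q)=1}}\frac{2}{H(p/q)}.
\end{equation}
We will show that the family
\begin{equation}\label{family}
\big(\log q,\ H(r)\,|x-\log r|\big),\qquad r=p/q>0,
\end{equation}
is admissible with mean $K$.

\subsection{Reduction to fractions}
Consider a gap with labels $(m,n)$, $(m',n')$ and with $E\delta$ small enough. After possibly exchanging the labels, we have
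\[
m^2-m'^2=lq,\qquad n'^2-n^2=lp
\]
with positive integers $l,p,q$ and $(p,q)=1$. The gap closes at $\alpha=r=p/q$. Put $\epsilon=|x-\log r|$ and
\[
S=\frac{m^2+m'^2}{lq}+\frac{n^2+n'^2}{lp}.
\]
A direct computation gives
\[
\delta=\frac\pi2\,l\sqrt{pq}\,\sinh\frac\epsilon2,\qquad E=\frac\pi8\,l\sqrt{pq}\,S\,e^{O(\epsilon)},\qquad E\delta=\frac{\pi^2}{32}\,pq\,l^2S\,\epsilon\,e^{O(\epsilon)}.
\]
Factoring the two differences of squares, we see that the least value of $l^2S$ in the class is $h(p,q)$. So the least value of $E\delta$ in the class is $H(r)\epsilon e^{O(\epsilon)}$.

By the Borel--Cantelli lemma, almost all $\alpha$ satisfy $\epsilon\gg_\alpha(q\log2q)^{-2}$ for all $r$. For such $\alpha$, every gap with $E\delta$ small has $\epsilon\ll E\delta/q^2$ and $l^2S\ll_\alpha(\log2q)^2$, and hence
\begin{equation}\label{Eq}
\log E=\log q+O_\alpha(\log\log3q).
\end{equation}

Now assume that \eqref{family} is admissible. Then \eqref{H1} gives the order of magnitude of $K$. Let $U=\log N$ and $\eta=y/K(U)$, and fix $\theta>0$. For almost all $\alpha$ and all large $N$ we have
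\[
X(-\infty,U-U^{1/2},(1-\theta)\eta)\leq\mathcal N(N,\eta)\leq X(-\infty,U+U^{1/2},(1+\theta)\eta).
\]
Trivially $K(u+1)-K(u)\ll1$, so $K(U\pm U^{1/2})\sim K(U)$. Part (a) follows from Proposition \ref{prop3}(a) on letting $\theta\to0$.

For part (b), note that $\Psi$ is unbounded for $\beta<1-2c$. By \eqref{Eq}, the fractions with $q\geq 3$ whose class contains a gap satisfying \eqref{small} form a set $\mathcal T$ as in Proposition \ref{prop3}(b). Moreover $\Psi(\log E)-\Psi(\log q)\ll_\alpha(\log q)^{-\beta}\log\log q$, which tends to zero. This proves (b).

\subsection{Admissibility}
Since $H(r)\gg pq$, the bound \eqref{H0} and the condition on indicator functions are clear. Assume \eqref{range}, and consider the measure
\[
\mu=\sum_{\substack{r=p/q,\ e^u<q\leq e^v\\|\log r|\leq C+5}}\frac{2}{H(r)}\,\delta_{\log r}.
\]
It includes every fraction that contributes to $X(u,v,\eta)$, and $\mu((0,1])=K(v)-K(u)$. We write $\|\cdot\|$ for total variation. Fractions with denominators at most $M$ are $M^{-2}$-separated, so
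\begin{equation}\label{triv}
\mu(\mathcal B)\ll(v-u)|\mathcal B|\quad\text{for every interval $\mathcal B$ with }|\mathcal B|\geq e^{-2u}.
\end{equation}
Let $\phi$ be a Schwartz function such that $\int\phi(x)e^{itx}dx$ equals $1$ for $|t|\leq1$ and $0$ for $|t|\geq2$. Write $\phi_T(x)=T\phi(Tx)$, and put
\[
T_0=u^{20},\qquad T=\exp(2u-u^\gamma),\qquad Y_0=\exp(u^{\gamma/4}),\qquad Y_1=\exp(u^{\gamma/2}).
\]
The next three propositions are proved in Sections \ref{sec6}, \ref{sec7} and \ref{sec8}.

\begin{prop}\label{prop5}
We have $\|\mu\|\asymp K(v)-K(u)\asymp(v-u)\kappa(u)$. The fractions whose numerator has no prime factor in $(Y_0,Y_1]$ contribute $O(\|\mu\|u^{-\gamma/5})$ to $\|\mu\|$.
\end{prop}

\begin{prop}\label{prop6}
We have
\[
\int_{-C}^{C}\big|\mu*\phi_{T_0}-(K(v)-K(u))\big|\ll\|\mu\|u^{-1/2}.
\]
\end{prop}

\begin{prop}\label{prop7}
We have
\[
\int_{-C}^{C}|\mu*\phi_T-\mu*\phi_{T_0}|\ll\|\mu\|u^{-\gamma/5}.
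\]
\end{prop}

Proposition \ref{prop5} contains \eqref{H1}. The function $X=X(u,v,\eta)$ is obtained from $\eta\mu$ by spreading each atom over an interval of length $O(e^{-2u})$. For a dyadic interval $\mathcal B$ of level $u-u^\gamma$, we thus get from \eqref{triv}
\[
\int_{\mathcal B}(X-\eta\,\mu*\phi_T)\ll\eta\int\frac{d\mu(x)}{(1+T\,\mathrm{dist}(x,\partial\mathcal B))^2}\ll\frac{\eta u}{T}\ll\eta ue^{-u^\gamma}|\mathcal B|.
\]
Hence Propositions \ref{prop6} and \ref{prop7} imply \eqref{H2}.

It remains to prove \eqref{H3}. Fix $r$, and consider the fractions $r'\neq r$ with $H(r)\leq H(r')\asymp H'$ whose intervals meet that of $r$. They lie within $O(\eta/H(r))$ of $r$. Their denominators, like that of $r$, are $\ll\min(H',e^{2v})^{1/2}$. So there are $\ll\eta\min(H',e^{2v})/H(r)$ of them, and each of their intervals has length $O(\eta/H')$. Summing over dyadic $H'\gg e^{2u}$ and then over $r$, we get $\EE X(X-1)\ll\eta^2(v-u)\|\mu\|$. This is \eqref{H3}, and the proof of Theorem \ref{thm2} is complete.

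\section{Proof of Proposition \ref{prop5}}\label{sec6}

Put $\rho=\kappa(u)^{1/2}$. Ford \cite[Corollary 2]{Fo} proved that
\begin{equation}\label{ford}
\#\{n\leq M\mid n\text{ has a divisor in }(z,2z]\}\asymp M\rho
\end{equation}
whenever $\log M\asymp u$ and $M^{1/3}\leq z\leq M^{2/3}$.

If $\chi(n)\leq4^j$, then $n$ has a divisor between $2^{-j-1}\sqrt n$ and $\sqrt n$. Estimating the terms with $\chi(n)>u^2$ trivially, we deduce that
\begin{equation}\label{chi}
\sum_{n\asymp M}\chi(n)^{-1/2}\ll M\rho.
\end{equation}
Now
\begin{equation}\label{Hsum}
\frac1{H(p/q)}\ll\sum_{l\leq u}\frac{\chi(lp)^{-1/2}\chi(lq)^{-1/2}}{lp\cdot lq}+\frac1{upq},
\end{equation}
and the pair $(lp,lq)$ determines $l$, $p$ and $q$. Summing over $O(v-u)$ dyadic ranges of $lq$, we obtain $\|\mu\|\ll(v-u)\rho^2$.

For the lower bound, apply \eqref{ford} with $z=\frac12\sqrt M$ to $M$ and to a small constant multiple of $M$. This yields a set $\mathcal A$ of $\gg M\rho$ integers $n\asymp M$, all in one dyadic interval, each with a divisor $s\in(z,2z]$. For $n<n'$ in $\mathcal A$ we have $1<n'/n\leq2$. We also have $H(n'/n)\ll M^2$, because $\chi(4n),\chi(4n')\ll1$.

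If $l\mid n$, then $s/(s,l)$ divides $n/l$, and it lies in one of $O(l^{1/4})$ dyadic intervals. By \eqref{ford}, the set $\mathcal A$ therefore contains $O(M\rho l^{-3/4})$ multiples of $l$ for $l\leq u$. Hence the number of pairs with $(n,n')>L$ is $O(M^2\rho^2L^{-1/2}+M^2/u)$. Taking for $L$ a large constant, we obtain $\gg M^2\rho^2$ distinct fractions in $(1,2]$ with denominator $\asymp M$ and $H\ll M^2$. Summing over a geometric sequence of $M$ gives $K(v)-K(u)\gg(v-u)\rho^2$. As $K(v)-K(u)\leq\|\mu\|$, the first assertion follows.

For the second assertion, let $f$ be the indicator function of the integers with no prime factor in $(Y_0,Y_1]$. The standard upper bound for sums of multiplicative functions \cite[Theorem 01]{HT} gives
\[
\sum_{n\leq M}f(n)w^{\Omega(n)}\ll Mu^{w(1-\gamma/4)-1}
\]
for fixed $0<w<2$ and $\log M\asymp u$. We follow Erd\H{o}s's argument for the multiplication table. Put $\xi=1/\log2$, so that $c=1-\xi+\xi\log\xi$. If $n$ has a divisor in $(z,2z]$, then
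\[
1\leq\xi^{\Omega(n)-\xi\log u}+\sum_{\substack{st=n\\z<s\leq2z}}(\xi/2)^{\Omega(s)+\Omega(t)-\xi\log u}.
\]
We multiply by $f(n)$ and sum over $n\leq M$. Each of the two terms gives $O(Mu^{-c-\xi\gamma/4})$. So \eqref{chi}, restricted to $f(n)=1$, holds with $\rho u^{-\gamma/5}$ in place of $\rho$. Since $f(lp)=f(p)$ for $l\leq u$, the assertion follows from \eqref{Hsum}.

\section{Proof of Proposition \ref{prop6}}\label{sec7}

\subsection{Cells}
Let $\tau=u^{-A}$ with a fixed $A\geq4$. For $j\geq0$, let $I_j$ be the set of primes whose logarithm lies in $((1+\tau)^j\log Y_0,(1+\tau)^{j+1}\log Y_0]$. By the prime number theorem, the reciprocals of the primes in $I_j$ have sum
\begin{equation}\label{pnt}
\log(1+\tau)+O(\exp(-u^{\gamma/9})).
\end{equation}
A \emph{cell} $\mathcal C$ is specified by an integer $q\in(e^u,e^v]$, a $Y_0$-smooth integer $p_0\leq e^{\sqrt u}$ coprime to $q$, and indices $0\leq j_1<\dots<j_k$. It consists of the pairs $(p,q)$ with
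\[
p=p_0p_1\cdots p_k,\qquad p_i\in I_{j_i}\quad(1\leq i\leq k).
\]
Let $p_{\mathcal C}$ be the smallest such $p$. We only consider cells with $|\log(p_{\mathcal C}/q)|\leq C+5$. Within a cell, $\log p$ varies by $O(\tau u)$.

The key point is that $h$ is stable under a common dilation of the $\log p_i$. Suppose that $(p,q)$ lies in a cell and that $p'=p_0p_1'\cdots p_k'$ with primes $p_i'$ satisfying $\log p_i'=(1+\theta+O(\tau))\log p_i$, where $\theta\ll1/u$. Then
\begin{equation}\label{stable}
\frac1{h(p',q)}=\frac{1+O(|\theta|\sqrt u+\tau u)}{h(p,q)}+O(e^{-\sqrt u}).
\end{equation}

To prove this, we may assume by symmetry that $h(p,q)\leq h(p',q)$, and also that $h(p,q)\leq e^{\sqrt u}$. Let $l$ and $lp=st$ attain the minimum in the definition of $h(p,q)$. Then $\log l$ and $\log(s/t)$ are $O(\sqrt u)$. We can write
\[
\log(s/t)=\log(s_0/t_0)+\sum_{i=1}^k\pm\log p_i,\qquad s_0t_0=lp_0,
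\]
so the signed sum is $O(\sqrt u)$ as well. Replacing each $p_i$ by $p_i'$ gives a factorization of $lp'$ with the same parities, and it changes $\log(s/t)$ by $O(|\theta|\sqrt u+\tau u)$. Since $\frac12(s/t+t/s)=\cosh\log(s/t)$, we get \eqref{stable}.

We now define
\[
\mu_\tau=\frac{64}{\pi^2}\sum_{\mathcal C}\frac{1}{h(p_{\mathcal C},q)}\sum_{(p,q)\in\mathcal C}\frac{\delta_{\log(p/q)}}{pq}
\]
and compare this measure with $\mu$ pair by pair. Recall from \cite[Theorem 07]{HT} that, for $M\geq z\geq Y\geq 2$ and an absolute constant $c_0>0$,
\begin{equation}\label{smooth}
\#\{n\leq M\mid\text{the $Y$-smooth part of $n$ exceeds }z\}\ll M\exp\Big(-c_0\frac{\log z}{\log Y}\Big).
\end{equation}
Fix $q$. Among the integers $p\asymp q$,
\begin{itemize}
\item a proportion $O(\exp(-c_0u^{1/4}))$ has $Y_0$-smooth part greater than $e^{\sqrt u}$;
\item a proportion $O(u/Y_0)$ shares a prime factor greater than $Y_0$ with $q$;
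\item a proportion $O(\tau\log u)$ is divisible by a product of two primes from the same $I_j$;
\item a proportion $O(\tau u)$ has $|\log(p/q)|=C+5+O(\tau u)$.
\end{itemize}
Every other pair $(p,q)$ occurs in both measures or in neither, and \eqref{stable} with $\theta=0$ compares its two weights. Hence
\begin{equation}\label{mutau}
\|\mu-\mu_\tau\|\ll\tau u^2.
\end{equation}
The same bound holds if both measures are restricted to any given set of pairs $(p,q)$.

\subsection{Dilation}
Take $\tau=u^{-22}$. We group the cells into \emph{strings}: two cells lie in the same string if they differ by adding the same integer to all of $j_1,\dots,j_k$. Along a string, indexed by this integer $b$, the atoms of the cells lie at
\[
\log(p_0/q)+L(1+\tau)^b+O(\tau u),
\]
where $L\asymp u$ depends only on the string and $(1+\tau)^b=1+O(1/u)$. The main terms have consecutive differences $L\tau(1+O(1/u))$.

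A string runs through the whole interval $[-C-4,C+4]$ unless it is stopped by the condition $j_1\geq0$. In that case all its numerators have a prime factor between $Y_0$ and $Y_0^{1+O(1/u)}$. By the prime number theorem, such strings have total mass $\ll(v-u)/u\ll\|\mu\|u^{-1/2}$, and we discard them.

By \eqref{pnt} and \eqref{stable}, the cells of a string all have the same mass up to a factor $1+O(u^{-1/2})$. Here we ignore the additive error in \eqref{stable}, whose total mass is $O(ue^{-\sqrt u})$. Since $T_0\tau u=1/u$, the convolution of one string with $\phi_{T_0}$ is a Riemann sum for $\int\phi=1$. It is therefore constant on $[-C,C]$ up to a factor $1+O(u^{-1/2})$. Summing over the strings and using \eqref{mutau}, we find a constant $M_0$ with
\[
\int_{-C}^C|\mu*\phi_{T_0}-M_0|\ll\|\mu\|u^{-1/2}.
\]
By \eqref{triv} we have $\int_0^1\mu*\phi_{T_0}=K(v)-K(u)+O(u/T_0)$. This determines $M_0$ to the required accuracy and completes the proof.

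\section{Proof of Proposition \ref{prop7}}\label{sec8}

We now take $\tau=u^{-4}$ and replace $\mu$ by $\mu_\tau$. We discard the cells in which $I_{j_1}$ lies entirely above $Y_1$, and those in which $I_{j_k}$ contains a prime below $\exp(u^{3/4})$. By \eqref{mutau}, Proposition \ref{prop5} and \eqref{smooth}, the total cost is $O(\|\mu\|u^{-\gamma/5})$.

The remaining cells have $k\geq2$. We sort them into $O(u^{10})$ groups according to $j_1$, $j_k$ and a dyadic range $M<q\leq2M$ with $e^u\leq M\leq e^v$. The weights are constant on cells, so the Fourier transform of one group factors as $D_1D_2D_3$, where
\[
D_1(t)=\sum_{p_1\in I_{j_1}}p_1^{-1+it},\qquad D_2(t)=\sum_{p_k\in I_{j_k}}p_k^{-1+it},
\]
\[
D_3(t)=\sum_{n\asymp M/(P_1P_2)}\ \sum_{M<q\leq2M}\frac{a(n,q)}{nq}\Big(\frac nq\Big)^{it}.
\]
Here $a(n,q)\ll1$, and $D_i$ is supported in $[P_i,2P_i]$ for $i=1,2$, with $Y_0\leq P_1\leq Y_1$ and $P_2\geq\exp(u^{3/4})$. By Cauchy--Schwarz and Plancherel it suffices to show that
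\begin{equation}\label{final}
\int_{T_0\leq|t|\leq2T}|D_1D_2D_3|^2\,dt\ll u^{-30}.
\end{equation}
Following \cite{MR}, we distinguish two cases according to the size of $D_1$.

Consider first the $t$ with $|D_1(t)|\leq u^{-20}$. The product $D_2D_3$ has the same shape as $D_3$, now with $n\asymp M/P_1$. Put $B=M^2/P_1$, and note that $B\geq T$. We insert a majorant whose Fourier transform has compact support, and use the mean square of the divisor function. This gives
\[
\int_{|t|\leq2T}|D_2D_3|^2dt\ll\frac{T}{B^2}\,\#\Big\{(n,q,n',q')\ \Big|\ nq'-n'q\ll\frac BT\Big\}\ll u^3.
\]
So these $t$ contribute $O(u^{-37})$ to \eqref{final}.

Let $\mathcal E$ be the set of the remaining $t$. By \cite[Lemma 8]{MR}, a $1$-separated set of $|t|\leq2T$ on which $|D_1(t)|\geq1/V$ has cardinality
\[
\ll(2T)^{2\log V/\log P_1}\,V^2\exp\Big(2\frac{\log2T}{\log P_1}\log\log2T\Big).
\]
Taking $V=u^{20}$, we see that $\mathcal E$ is covered by $M^{o(1)}$ unit intervals. The van der Corput estimates \cite[Chapter 8]{IK} give
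\[
\sum_{M<q\leq2M}q^{it}\ll\frac{M}{1+|t|}+M^{6/7}\qquad(|t|\leq M^2).
\]
By duality (the Hal\'asz--Montgomery argument) it follows that
\[
\int_{\mathcal E}\Big|\sum_{M<q\leq2M}\frac{a(n,q)}{q^{1+it}}\Big|^2dt\ll\frac{M\log M+M^{6/7+o(1)}}{M}\ll u
\]
for each $n$. Minkowski's inequality then gives $\int_{\mathcal E}|D_3|^2dt\ll u$.

Finally, $\log P_2\geq u^{3/4}$, so the Vinogradov--Korobov zero-free region gives
\[
D_2(t)\ll\frac{u}{1+|t|}+u^{-20}\qquad(|t|\leq2T),
\]
see \cite[Lemma 2]{MR2}. Thus $D_2\ll u^{-19}$ on $\mathcal E$. As $D_1\ll1$, the set $\mathcal E$ also contributes $O(u^{-37})$. This proves \eqref{final}, and with it the proposition.

\end{document}
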